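\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\BP}[1]{BP\langle #1\rangle}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\gr}{gr}

\begin{document}

\title{The Infinite Loop Structures of Wilson Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a connected $p$-complete infinite loop space of finite type with torsion free homotopy and cohomology is built, as an infinite loop space, from the spectra $\BP{m}$, with one layer for each height. In particular, for $k\geq1$ the space $\Omega^\infty\Sigma^k\BP{n}$ has a unique infinite loop structure exactly when $k>2(1+p+\cdots+p^{n-1})$. This extends the theorem of Adams and Priddy on $BSU$ to all heights, at all primes.
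\end{abstract}

\maketitle

\section{Introduction}\label{sec1}

Let $p$ be a prime and let $Z$ be a connected $p$-complete space. An infinite loop structure on $Z$ is a connective spectrum $X$ with
$$\Omega^\infty X\simeq Z.$$
We call the structure unique if all such spectra are equivalent. This paper asks how much of $X$ can be read off from $Z$. The basic result is due to Adams and Priddy \cite{AP}, who proved in 1976 that $BSU$ and $BSO$ have unique infinite loop structures at every prime. For this purpose they studied the stable Picard groups of small subalgebras of the Steenrod algebra, and found that
$$Pic(A(1))=\Z\oplus\Z\oplus\Z/2.$$

Parts of their argument have since been carried to higher heights. Bhattacharya and Ricka \cite{BR} for $n=2$, and Pan and Yan \cite{PY} for all $n\geq2$, proved that
$$Pic(A(n))=\Z\oplus\Z.$$
Angeltveit and Lind \cite{AL}, with a correction and a $p$-local extension by Lee \cite{Lee}, proved that $\BP{n}$ is determined by its cohomology when $p$ is odd or $n\leq3$. These results concern the cohomology of the spectrum. The theorem of Adams and Priddy starts from the space alone, and we know of no published analogue of it above height one.

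The higher analogues of $BSU$ were found by Wilson \cite{W1,W2}. Put
$$\kappa_0=0,\qquad \kappa_m=2(1+p+\cdots+p^{m-1}).$$
We say that an integer $k\geq1$ has \emph{height} $m$ if $\kappa_m<k\leq\kappa_{m+1}$. The $k$-th \emph{Wilson space} is then
$$Y_k=\Omega^\infty\Sigma^k\BP{m},$$
and we say that it has height $m$ as well. Wilson proved that a simply connected $p$-local $H$-space of finite type with torsion free homotopy and homology is a product of such spaces. His decomposition does not respect infinite loop structures. Our main result says what remains of it for spectra.

\begin{thm}[Theorem \ref{structure}]\label{intro1}
Let $X$ be a $0$-connected $p$-complete spectrum of finite type. The following are equivalent.

(1) The groups $\pi_*X$ and $H^*(\Omega^\infty X;\Z_p)$ are torsion free.

(2) There are fibre sequences
$$X_{m+1}\to X_m\to T_m\qquad(m\geq0),\qquad X_0=X,$$
such that $X_m$ is $\kappa_m$-connected, $\pi_*X_m\to\pi_*T_m$ is onto, and $T_m$ is a finite sum of spectra $\Sigma^k\BP{m}$ with $k$ of height $m$.

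The spectra $T_m$ are determined by the ranks of the groups $\pi_iX$.
\end{thm}

So two infinite loop structures on such a space can differ only in the way that different heights are glued together. When only one height occurs there is nothing to glue.

\begin{thm}[Corollaries \ref{same height} and \ref{main result}]\label{intro2}
Let $p$ be any prime.

(1) A finite product of $p$-complete Wilson spaces of the same height has a unique infinite loop structure.

(2) For $n\geq0$ and $k\geq1$, the $p$-complete space $\Omega^\infty\Sigma^k\BP{n}$ has a unique infinite loop structure if and only if $k>\kappa_n$.
\end{thm}

Since $BSU\simeq Y_4\times Y_6\times\cdots\times Y_{2p}$, part (1) contains the $p$-complete theorem of Adams and Priddy for $BSU$, and likewise for $BSO$ at odd primes. We do not treat the higher analogues of $BSO$ at the prime $2$. Theorem \ref{intro1} also describes the spectra of units of rings such as $MU$ and $tmf_1(3)$ (Corollary \ref{units}). Work of Hahn and Senger on units at height two is announced in \cite{Lee}. We have not seen it, and it may overlap with the height two case of our results.

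The proof does not compute the cohomology of $X$, and it does not use Picard groups. A relation of Ravenel and Wilson \cite{RW} shows that multiplication by $v_j$ is visible on the space in degrees above $\kappa_j$. From this we deduce that $\pi_*X_m$ behaves like a free module over $\Z_p[v_1,\dots,v_m]$, although $X_m$ is not assumed to be a module over any ring spectrum. We then show that this freeness suffices to construct stable maps from $X_m$ to suspensions of $\BP{m}$.

Section \ref{sec2} collects the background. Section \ref{sec3} constructs the stable maps (Theorem \ref{reduction}). Section \ref{sec4} proves the freeness and deduces the main results.

From now on all spectra, including $BP$, suspension spectra and smash products, are $p$-completed. A spectrum has finite type if it is bounded below and its homotopy groups are finitely generated $\Z_p$-modules. Homology of spaces is reduced unless stated otherwise.

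\section{Preliminaries}\label{sec2}

\subsection{Brown--Peterson homology}\label{BP}

We write $BP_*=\Z_p[v_1,v_2,\dots]$ with the Araki generators, so $|v_i|=2p^i-2$. Put
$$v_0=p,\qquad I_j=(v_0,\dots,v_{j-1}),\qquad I=(v_0,v_1,\dots).$$
We regard $BP$ as an associative ring spectrum \cite{BM}, and $\BP{m}$ as a $BP$-module with homotopy $\Z_p[v_1,\dots,v_m]$.

Let $\Gamma=BP_*BP=BP_*[t_1,t_2,\dots]$. The monomials $t^J$ form a basis of $\Gamma$ for both the left and the right unit. For the $I$-adic filtration we have
$$\gr BP_*=Q=\F_p[q_0,q_1,\dots],\qquad \gr\Gamma=Q[t_1,t_2,\dots],$$
where $q_i$ is the class of $v_i$. By \cite[Section 4.3]{Ra}, the class of $\eta_R(v_n)$ is
$$r_n=\sum_{i=0}^nq_it_{n-i}^{p^i}\qquad(t_0=1).$$
In particular $\gr\Gamma$ is also the polynomial algebra over $\F_p$ on the $t_n$ and the $r_n$.

\subsection{Torsion free spaces}

\begin{lem}\label{collapse}
Let $T$, $X$ and $X'$ be spectra of finite type. Suppose that $H^*(T;\Z_p)$, $\pi_*X$ and $\pi_*X'$ are torsion free.

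(1) $BP_*T$ is a free $BP_*$-module.

(2) For each $x\in\pi_dX$ there is a map $g:\Sigma^dBP\to X$ with $g_*(1)=x$.

(3) If $X\to X'$ is onto on homotopy groups, then $[T,X]\to[T,X']$ is onto.
\end{lem}

\begin{proof}
The $k$-invariants of a spectrum of finite type have finite order. So the differentials in the Atiyah--Hirzebruch spectral sequences for $BP_*T$, $X^*BP$, $X^*T$ and $X'^*T$ take torsion values. The $E_2$-terms are torsion free, so these spectral sequences collapse. This gives (1) and (2). In (3), the map $\pi_*X\to\pi_*X'$ is a split surjection of $\Z_p$-modules. Hence the map of $E_\infty$-terms is onto, and the filtrations are complete.
\end{proof}

\begin{cor}\label{section}
Let $X''\to X\to X'$ be a fibre sequence of $0$-connected spectra of finite type with torsion free homotopy. Suppose that $\pi_*X\to\pi_*X'$ is onto and that $H^*(\Omega^\infty X';\Z_p)$ is torsion free. Then $\Omega^\infty X\to\Omega^\infty X'$ has a section, and
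$$\Omega^\infty X\simeq\Omega^\infty X''\times\Omega^\infty X'.$$
\end{cor}

\begin{proof}
Apply Lemma \ref{collapse}(3) to the counit $\Sigma^\infty\Omega^\infty X'\to X'$ to get the section. Adding it to the inclusion of the fibre gives the equivalence.
\end{proof}

\begin{defi}
A \emph{Wilson spectrum} is a $0$-connected spectrum $X$ of finite type such that $\pi_*X$ and $H^*(\Omega^\infty X;\Z_p)$ are torsion free.
\end{defi}

This condition depends only on the space $\Omega^\infty X$. The examples come from the following theorem.

\begin{thm}[Wilson \cite{W1}, Section 5 of \cite{W2}]\label{wilson}
The identity component of $\Omega^\infty\Sigma^kBP$ has torsion free cohomology for all $k$. So does the identity component of $\Omega^\infty\Sigma^k\BP{m}$ for $k\leq\kappa_{m+1}$.
\end{thm}

\subsection{The unstable Hurewicz map}

For a spectrum $X$, let
$$h:\pi_iX=\pi_i\Omega^\infty X\to BP_i(\Omega^\infty X)\qquad(i\geq1)$$
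be the Hurewicz map. The next lemma is a standard consequence of the main relation of \cite{RW}; compare \cite{BJW}. We include the proof because the exact range matters.

\begin{lem}\label{hurewicz}
Let $j\geq1$ and $d>\kappa_j$. For every map $g:\Sigma^dBP\to X$,
$$h(g_*v_j)\equiv v_j\,h(g_*1)\pmod{I_jBP_*(\Omega^\infty X)}.$$
\end{lem}

\begin{proof}
By naturality we may take $X=\Sigma^dBP$, and we may work with the $p$-local $BP$. Put $E_d=\Omega^\infty\Sigma^dBP$. Consider the Hopf ring formed by the unreduced $BP$-homology of the spaces $E_{2i}$. Its $*$-indecomposables form a commutative $BP_*$-algebra $R$ under the circle product, and $a\mapsto[a]-[0]$ is a second ring map $BP_*\to R$. Let $w_i$ be the image of $v_i$ under the second map. Let $G$ and $G'$ be the formal group laws over $R$ given by the two maps.

By \cite[Theorem 3.8]{RW}, the series $b(x)=\sum_{i\geq1}b_ix^i$ defined by the complex orientation $\mathbb{CP}^\infty\to E_2$ is a homomorphism from $G$ to $G'$. Hence
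$$b([p]_G(x))=[p]_{G'}(b(x)).$$
Work in $R/I_jR$. The left side is $v_jb_1x^{p^j}$ plus higher terms. Modulo $(w_1,\dots,w_{i-1})$, the right side is $w_ib_1^{p^i}x^{p^i}$ plus higher terms. Therefore
$$w_ib_1^{p^i}\in(w_1,\dots,w_{i-1})\quad(i<j),\qquad w_jb_1^{p^j}-v_jb_1\in(w_1,\dots,w_{j-1}).$$
By induction, $b_1^{p+\cdots+p^i}$ annihilates $(w_1,\dots,w_i)$ for $i<j$. Multiplying the last relation by $b_1^{p+\cdots+p^{j-1}}$ gives
$$w_jb_1^{\kappa_j/2+p^j-1}=v_jb_1^{\kappa_j/2}.$$
The class $b_1$ is the Hurewicz image of the unit $S^2\to E_2$. So this says that $h(v_j)\equiv v_jh(1)$ in $BP_*(E_{\kappa_j})$, modulo $I_j$ and $*$-decomposables. The homology suspension kills decomposables and commutes with $h$. Applying it $d-\kappa_j\geq1$ times proves the lemma.
\end{proof}

\section{Reduction to the spectra $\BP{m}$}\label{sec3}

Fix $m\geq0$. In this section $v^A$ always denotes a monomial in $v_1,\dots,v_m$.

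\begin{defi}
A connective spectrum $X$ of finite type is \emph{$m$-free} if there are maps $g_w:\Sigma^{|w|}BP\to X$, indexed by a graded set of generators $w$, such that the elements $g_{w*}(v^A)$ form a $\Z_p$-basis of $\pi_*X$.
\end{defi}

Our aim is to map such a spectrum onto suspensions of $\BP{m}$ (Theorem \ref{reduction}). The obstructions are controlled by a Koszul complex. Put $Q_m=\F_p[q_0,\dots,q_m]$ and
$$K=Q_m[t_1,t_2,\dots]\otimes\Lambda(\tau_{m+1},\tau_{m+2},\dots),\qquad \partial\tau_n=\sum_{i=0}^mq_it_{n-i}^{p^i}.$$
Here $q_n$, $t_n$ and $\tau_n$ have degree $2p^n-2$, and the homological degree counts the $\tau$'s. Give $t_n$ and $\tau_n$ \emph{weight} $p^n$, and give the $q_i$ weight $0$. The part $K_a$ of weight $a$ is a bounded complex of finitely generated free $Q_m$-modules. Let
$$D_a=\Hom_{Q_m}(K_a,Q_m).$$
We write $H^{j,d}$ for the $j$-th cohomology of the subcomplex of maps that raise degree by $d$.

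\begin{prop}\label{vanishing}
$H^{j,d}(D_a)=0$ for all $a$, all $j\geq1$ and all $d\geq1-2p^m$.
\end{prop}

The complexes $D_a$ are the ones studied in \cite{AL,Lee}, where vanishing is proved for odd $j$ when $p$ is odd, and in low heights when $p=2$. We need every $j$ and every prime, so we give a separate proof. It uses the familiar method of killing cohomology by Frobenius (see \cite{Ar}).

Suppose that $m\geq1$. Let $S=\F_p[z_1,\dots,z_m]$ with $|z_i|=2$, and make $S$ a $Q_m$-algebra by $q_0\mapsto0$ and $q_i\mapsto z_i^{p^i-1}$. Let $B=\operatorname{Proj}S=\mathbb{P}^{m-1}$ and $L=\cO(-1)$. Then $q_i$ is a map $L^{p^i}\to L$. Writing $F$ for the $p$-th power map, we get an additive map of total spaces
$$v=\sum_{i=1}^mq_iF^i:L\to L,$$
whose coefficients have no common zero.

\begin{lem}\label{factor}
There are a finite surjective map $\pi:\widetilde B\to B$, line bundles $L_0,\dots,L_m$ on $\widetilde B$ with $L_0=L_m=\pi^*L$, and additive maps
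$$f_j=\alpha_j+\beta_jF:L_{j-1}\to L_j\qquad(1\leq j\leq m),$$
such that $\alpha_j$ and $\beta_j$ have no common zero and $f_m\circ\cdots\circ f_1=\pi^*v$.
\end{lem}

\begin{proof}
Put $B_0=B$ and $L_0=L$. Let $B_j\to B_{j-1}$ be the $\mathbb{P}^1$-bundle of line bundle quotients
$$(\alpha_j,\beta_j):L_{j-1}\oplus L_{j-1}^p\to L_j.$$
Over a field, a composite of nonzero additive polynomials is nonzero. So the coefficients of $f_m\circ\cdots\circ f_1$ make $L_m$ a quotient of $\bigoplus_{i=0}^mL^{p^i}$ on $B_m$. Let $\widetilde B\subset B_m$ be the closed subscheme on which this quotient equals the one defined by $v$.

Over an algebraically closed field, a nonzero additive polynomial of degree at most $p^m$ is a composite of $m$ polynomials $\alpha x+\beta x^p$, where $\beta=0$ is allowed \cite{Ore}. Up to scalars there are only finitely many such factorizations. Indeed, $f_1$ is the identity, or $F$, or is determined by a subgroup of order $p$ in the finite group of roots, and $f_1$ determines the composite of the other factors. So the projective map $\widetilde B\to B$ is surjective with finite fibres.
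\end{proof}

Let $\mathcal{K}_a$ be the complex of vector bundles on $B$ associated with $K_a\otimes_{Q_m}S$.

\begin{lem}\label{negative}
Let $a\geq p^{m+1}$. Then $\pi^*\mathcal{K}_a$ is a resolution of a vector bundle $\mathcal{F}_a$. This bundle has a finite filtration whose quotients are line bundles $\Lambda$ such that $\Lambda^{-1}\otimes\pi^*\cO(-1)$ is ample.
\end{lem}

\begin{proof}
For $0\leq j\leq m$, let $\mathcal{A}_j$ be the symmetric algebra on
$$\bigoplus_{n>j}L_j^{-1}\otimes L_0^{p^n},$$
where the $n$-th summand has weight $p^n$. Locally it is a polynomial algebra on generators $y_{j,n}$, the coefficients of an additive series $\sum_ny_{j,n}F^n$ from $L_0$ to $L_j$. We have $y_{0,n}=t_n$. Composition with $f_j$ defines a map
$$\mathcal{A}_j\to\mathcal{A}_{j-1},\qquad y_{j,n}\mapsto\alpha_jy_{j-1,n}+\beta_jy_{j-1,n-1}^p.$$
The composite $\mathcal{A}_m\to\mathcal{A}_0$ sends $y_{m,n}$ to $\partial\tau_n$.

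Fix $j\geq1$ and abbreviate $y_n=y_{j-1,n}$. Where $\alpha_j$ is invertible, $\mathcal{A}_{j-1}$ is free over $\mathcal{A}_j$ on the powers $y_j^N$. Where $\beta_j$ is invertible, it is spanned by the monomials $\prod_{n\geq j}y_n^{e_n}$ with $0\leq e_n<p$. A count of ranks in each weight shows that these form a basis. In both cases there is one basis element in each weight $Np^j$. Hence
$$\mathcal{A}_{j-1}\otimes_{\mathcal{A}_j}\cO=\bigoplus_{N\geq0}\Lambda_{j,N},$$
where $\Lambda_{j,N}$ is a line bundle of weight $Np^j$. Filtering $\mathcal{A}_{j-1}$ by the submodules generated in bounded weight gives the quotients $\mathcal{A}_j\otimes\Lambda_{j,N}$.

It follows that $\mathcal{A}_0$ is locally free over $\mathcal{A}_m$. So the Koszul complex $\bigoplus_a\pi^*\mathcal{K}_a$ is a resolution of $\mathcal{A}_0\otimes_{\mathcal{A}_m}\cO$. The part $\mathcal{F}_a$ of weight $a$ is filtered with quotients
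$$\Lambda=\Lambda_{1,N_1}\otimes\cdots\otimes\Lambda_{m,N_m},\qquad\sum_jN_jp^j=a.$$

Next we identify $\Lambda_{j,N}$. Write $N=\sum_{n\geq j}e_np^{n-j}$ in base $p$, and put $s=\sum e_n$ and $u=(N-s)/(p-1)$. Where $\beta_j$ is invertible, the relations $\alpha_jy_n+\beta_jy_{n-1}^p=0$ give
$$y_j^N=(-\alpha_j/\beta_j)^u\prod y_n^{e_n}.$$
So the generators $y_j^N/\alpha_j^u$ and $(-\beta_j)^{-u}\prod y_n^{e_n}$ on the two open sets glue, and
$$\Lambda_{j,N}\cong\bigl(L_{j-1}^{-1}\otimes L_0^{p^j}\bigr)^N\otimes\bigl(L_j\otimes L_{j-1}^{-1}\bigr)^u.$$

Let $C\subset\widetilde B$ be a complete integral curve, and put $\ell_j=-\deg L_j|_C$. Since $\pi$ is finite, $\ell=\ell_0=\ell_m$ is positive. One of $\alpha_j$ and $\beta_j$ is nonzero on $C$, so $\ell_j\leq\max(\ell_{j-1},p\ell_{j-1})$. By descending induction all $\ell_j$ are positive. Thus $\ell_j\leq p\ell_{j-1}$, and
$$p^{-m}\ell\leq\ell_j\leq p^j\ell.$$
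Using $N=s+(p-1)u$, we find
\begin{align*}
-\deg\Lambda_{j,N}|_C&=N(p^j\ell-\ell_{j-1})-u(\ell_{j-1}-\ell_j)\\
&=s(p^j\ell-\ell_{j-1})+u\bigl((p-1)p^j\ell-p\ell_{j-1}+\ell_j\bigr)\\
&\geq(s+p^{-m}u)\ell.
\end{align*}
Since $a\geq p^{m+1}$, we have $\sum N_j\geq2$. So the numbers $s$ for the factors of $\Lambda$ add up to at least $1$, and if they add up to exactly $1$ then some $u$ is positive. Therefore
$$-\deg\Lambda|_C\geq(1+p^{-m})\ell$$
for every $C$. This shows that $\Lambda^{-1}\otimes\pi^*\cO(-1)$ is the sum of a nef class and the ample class $p^{-m}\pi^*\cO(1)$. It is ample by Kleiman's theorem \cite[Corollary 1.4.10]{La}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{vanishing}]
If $m=0$, a nonzero cochain with $j\geq1$ has $d\leq-|\tau_1|\leq-2$. If $a<p^{m+1}$, then $K_a$ involves no $\tau_n$. So assume that $m\geq1$ and $a\geq p^{m+1}$.

Put $D'=\Hom_{Q_m}(K_a,S)$, and let $e\geq-1$. Every basis element of $K_a$ has degree at least $2$. So the terms of $\mathcal{K}_a^\vee(e)$ are sums of line bundles of nonnegative degree, and
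$$H^{j,2e}(D')=\mathbb{H}^j(B,\mathcal{K}_a^\vee(e)).$$
Let $\pi_i$ be the composite of $\pi$ with the $i$-th power of the absolute Frobenius $\mathrm{Fr}$ of $\widetilde B$. It is finite and surjective. A regular ring of characteristic $p$ is a direct summand of each of its module-finite extensions \cite{Ho}. Applying this to $S$ and the section ring of $\pi_i^*\cO(1)$, we see that $\cO_B\to\pi_{i*}\cO_{\widetilde B}$ splits. Hence $H^{j,2e}(D')$ injects into
$$\mathbb{H}^j\bigl(\widetilde B,\pi_i^*\mathcal{K}_a^\vee(e)\bigr)=H^j\bigl(\widetilde B,\mathrm{Fr}^{i*}(\mathcal{F}_a^\vee\otimes\pi^*\cO(e))\bigr).$$
By Lemma \ref{negative}, the bundle on the right is filtered by the $p^i$-th powers of finitely many fixed ample line bundles. By Serre's vanishing theorem the group is zero for $j\geq1$ and large $i$. Thus $H^{j,d}(D')=0$ for $j\geq1$ and $d\geq-2$.

The ring $S$ is free over $Q_m/q_0$ on a set of monomials which includes $z_m^{p^m-2}$. So $D_a/q_0$, shifted up in degree by $2p^m-4$, is a summand of $D'$. This gives $H^{j,d}(D_a/q_0)=0$ for $j\geq1$ and $d\geq2-2p^m$. The same holds for $d=1-2p^m$, since odd degrees vanish. In this range $q_0$ therefore acts surjectively on $H^{j,d}(D_a)$. That group is a finitely generated $\F_p[q_0]$-module, graded by the number of $q$'s, so it is zero.
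\end{proof}

We now connect $K$ with an $m$-free spectrum $X$. The maps $g_w$ induce a map of left $BP_*$-modules
$$\Phi=\bigoplus_w\Gamma\cdot w\longrightarrow M=BP_*X.$$
Put $c=2p^m-1$, so that
$$|v_m|<c<|v_{m+1}|.$$
We filter these modules by \emph{level}. Elements of $I^s\subset BP_*$ have level at least $cs$. Elements of $I^s\Gamma\cdot w$ have level at least $cs+|w|$. We give $M$ the image of the filtration of $\Phi$. In each degree these are filtrations of finitely generated $\Z_p$-modules which define the $p$-adic topology, so they are complete. The choice of $c$ makes the associated graded module independent of the way $X$ is glued together.

\begin{lem}\label{graded}
The map $\Phi\to M$ is onto, and it induces an isomorphism
$$\bigoplus_wQ[t_1,t_2,\dots]/(r_n:n>m)\cdot w\;\cong\;\gr M.$$
\end{lem}

\begin{proof}
Filter $BP\wedge X$ by the skeleta of $BP$. The resulting spectral sequence has $E^2=H_*(BP;\Z_p)\otimes\pi_*X$. For $x\in BP_*$, the image of $t^J\eta_R(x)w$ in $M$ has skeletal filtration at most $|t^J|$, with leading term $t^J\otimes g_{w*}(x)$. The leading terms with $x=v^A$ form a basis of $E^2$, so the spectral sequence collapses. Let $\Phi'\subset\Phi$ be the $\Z_p$-span of the elements $t^J\eta_R(v^A)w$. It follows that $\Phi'\to M$ is bijective, and that skeletal filtration $i$ is spanned by the basis elements with $|t^J|\leq i$.

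Let $n>m$. In $M$, the element $t^J\eta_R(v_n)w$ is a combination of basis elements $t^{J'}\eta_R(v^{A})w'$ with $|t^{J'}|\leq|t^J|$. Comparing degrees gives
$$|v^A|+|w'|\geq|v_n|+|w|>c+|w|.$$
Each factor of $v^A$ has degree less than $c$. So these basis elements all have level greater than $c+|w|$, which is the level of $t^J\eta_R(v_n)w$ in $\Phi$. Hence $t^Jr_nw$ maps to zero in $\gr M$.

These elements generate $\bigoplus_w(r_n:n>m)\cdot w$ as a $Q$-module. So the map in the statement is defined and onto. Its source is $\gr\Phi'$, by Section \ref{BP}. By completeness, each filtration subgroup of $\Phi'$ maps onto the corresponding subgroup of $M$. The bijection $\Phi'\to M$ is therefore an isomorphism of filtered groups.
\end{proof}

\begin{thm}\label{reduction}
Let $X$ be $m$-free and $\kappa_m$-connected. Then there is a map
$$X\to T=\bigvee_{|w|\leq\kappa_{m+1}}\Sigma^{|w|}\BP{m}$$
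which is onto on all homotopy groups and bijective in degrees at most $\kappa_{m+1}$.
\end{thm}

\begin{proof}
Put $N=\pi_*\BP{m}$, filtered as a quotient of $BP_*$, so that $\gr N=Q_m$. By Lemma \ref{graded}, $\gr M$ has a free Koszul resolution over $Q$ with basis
$$t^J\tau_{n_1}\cdots\tau_{n_j}w\qquad(m<n_1<\cdots<n_j).$$
Such a basis element has level $cj+|w|$. Since the filtrations are complete, this resolution lifts to a filtered free resolution $P_\bullet\to M$ over $BP_*$ with the same basis.

Fix $d$. Let $C^j$ be the group of $BP_*$-linear maps $P_j\to N$ that raise degree by $d$. Filter it by the amount by which a map raises level. We claim that this filtration is bounded below and complete, with finite quotients. For $m=0$ only finitely many basis elements contribute, so this is clear. For $m\geq1$, a basis element of degree $e$ has level at most $cj+e$, while every element of $N_{e+d}$ has level at least $c(e+d)/|v_m|$. The difference tends to infinity with $e$, because $c>|v_m|$. This proves the claim.

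Consequently
$$H^j(\gr C^\bullet)=\bigoplus_{w,a}H^{j,d+|w|}(D_a).$$
If $d\geq-\kappa_{m+1}$, then $d+|w|\geq\kappa_m+1-\kappa_{m+1}=1-2p^m$. So these groups vanish for $j\geq1$ by Proposition \ref{vanishing}. Successive approximation now gives two conclusions for $d\geq-\kappa_{m+1}$:
\begin{enumerate}
\item[(a)] $\Ext^{j,d}_{BP_*}(M,N)=0$ for $j\geq1$;
\item[(b)] every homogeneous cocycle in $\gr C^0$ is the leading term of a $BP_*$-linear map $M\to N$.
\end{enumerate}

Let $|w|\leq\kappa_{m+1}$. There is a $Q$-linear map $\gr M\to Q_m$ that sends $w$ to $1$ and all other elements $t^Jw'$ to $0$. By (b) it lifts to a map $\phi_w:M\to N$ of degree $d=-|w|$. Consider the universal coefficient spectral sequence \cite[Theorem IV.4.1]{EKMM}
$$\Ext_{BP_*}(BP_*X,N)\Longrightarrow\BP{m}^*X.$$
The obstructions to realizing $\phi_w$ lie in $\Ext^{j,d+j-1}$ for $j\geq2$, and these groups vanish by (a). So $\phi_w$ comes from a map $X\to\Sigma^{|w|}\BP{m}$. Together these maps define $X\to T$.

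Filter $\pi_*T$ by giving the generator $1_w$ of the summand indexed by $w$ level $|w|$. The Hurewicz image of $g_{w*}(p^iv^A)$ in $M$ is $\eta_R(p^iv^A)w$. Hence, for $|w|\leq\kappa_{m+1}$, its image in $\pi_*T$ has leading term $q_0^iq^A1_w$. These leading terms form a basis of $\gr\pi_*T$, so $\pi_*X\to\pi_*T$ is onto. In degrees at most $\kappa_{m+1}$ both groups are free of the same rank, so the map is bijective there.
\end{proof}

\section{Infinite loop structures of Wilson spaces}\label{sec4}

To apply Theorem \ref{reduction}, we must obtain $m$-freeness from a hypothesis on the space alone.

\begin{prop}\label{free}
A $\kappa_m$-connected Wilson spectrum $X$ is $m$-free.
\end{prop}

\begin{proof}
Put $Z=\Omega^\infty X$. For $1\leq j\leq m+1$, let
$$U_j=h^{-1}(I_jBP_*Z)\subset\pi_*X.$$
We first describe these subgroups stably. By Lemma \ref{collapse}(2) there is a map $f:P\to X$, onto on homotopy groups, where $P$ is a sum of finite type of spectra $\Sigma^dBP$ with $d>\kappa_m$. We claim that
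\begin{equation}\label{U}
U_j=f_*(I_j\pi_*P)\qquad(1\leq j\leq m+1).
\end{equation}

Each $y\in\pi_dP$ defines a $BP$-module map $\Sigma^dBP\to P$. Lemma \ref{hurewicz}, applied to its composite with $f$, shows that $h(f_*(v_iy))\in I_{i+1}BP_*Z$ for $1\leq i\leq m$. The same is clear for $i=0$. This proves one inclusion in \eqref{U}.

For the other, use Lemma \ref{collapse}(3) to lift the counit $\Sigma^\infty Z\to X$ to $P$. Since $P$ is a $BP$-module, the lift induces a $BP_*$-linear map $\sigma:BP_*Z\to\pi_*P$ with $f_*\sigma h=\mathrm{id}$. If $x\in U_j$, then $\sigma h(x)\in I_j\pi_*P$. So $x\in f_*(I_j\pi_*P)$, and \eqref{U} follows. In particular $U_1=p\,\pi_*X$.

Now let $1\leq j\leq m$. By definition, $h$ embeds $\pi_*X/U_j$ in $BP_*Z/I_jBP_*Z$. By Lemmas \ref{collapse}(2) and \ref{hurewicz}, the image is closed under multiplication by $v_j$. This defines an operator $V_j$ on $\pi_*X/U_j$. For every $g:\Sigma^dBP\to X$ with $d>\kappa_m$ and every $x\in BP_*$, it satisfies
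$$V_j(g_*x)=g_*(v_jx),$$
as one sees by composing $g$ with multiplication by $x$. The operator $V_j$ is injective, because $BP_*Z$ is free over $BP_*$ by Lemma \ref{collapse}(1). Its image is $U_{j+1}/U_j$, by \eqref{U}. So we have exact sequences
$$0\to\pi_*X/U_j\xrightarrow{V_j}\pi_*X/U_j\to\pi_*X/U_{j+1}\to0.$$

Choose homogeneous elements $w\in\pi_*X$ that lift a basis of $\pi_*X/U_{m+1}$, and extend them to maps $g_w:\Sigma^{|w|}BP\to X$. By descending induction on $j$, the images under the $g_{w*}$ of the monomials in $v_j,\dots,v_m$ form an $\F_p$-basis of $\pi_*X/U_j$. For $j=1$ this is a basis of $\pi_*X/p$. As $\pi_*X$ is free of finite type, the elements $g_{w*}(v^A)$ form a $\Z_p$-basis.
\end{proof}

\begin{remark}
The homotopy groups of $X$ alone would not suffice. The spectrum $\BP{2}/v_1^{p+1}$ has the same homotopy groups as $\BP{1}$, but it is not $1$-free.
\end{remark}

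\begin{thm}\label{structure}
A $0$-connected spectrum $X$ of finite type is a Wilson spectrum if and only if there are fibre sequences
$$X_{m+1}\to X_m\to T_m\qquad(m\geq0),\qquad X_0=X,$$
such that $X_m$ is $\kappa_m$-connected, $\pi_*X_m\to\pi_*T_m$ is onto, and
$$T_m\simeq\bigvee_{\kappa_m<k\leq\kappa_{m+1}}\bigl(\Sigma^k\BP{m}\bigr)^{\vee n_k}$$
for some integers $n_k\geq0$. The $n_k$ are determined by the ranks of the groups $\pi_iX$.
\end{thm}

\begin{proof}
Let $X$ be a Wilson spectrum. Suppose that we have constructed $X_m$, and that it is a $\kappa_m$-connected Wilson spectrum. By Proposition \ref{free} it is $m$-free, so Theorem \ref{reduction} gives a map $X_m\to T_m$. Its fibre $X_{m+1}$ is $\kappa_{m+1}$-connected and has torsion free homotopy. By Theorem \ref{wilson} and Corollary \ref{section},
\begin{equation}\label{split}
\Omega^\infty X_m\simeq\Omega^\infty X_{m+1}\times\Omega^\infty T_m.
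\end{equation}
So $\Omega^\infty X_{m+1}$ is a retract of $\Omega^\infty X_m$, and $X_{m+1}$ is again a Wilson spectrum. This completes the induction.

Conversely, suppose that the fibre sequences are given. Each group $\pi_iX_m$ is a finite iterated extension of torsion free groups, so it is torsion free. Hence \eqref{split} holds for all $m$. Through any given dimension, $\Omega^\infty X$ therefore has the cohomology of a finite product of Wilson spaces, which is torsion free.

Finally, write $m(k)$ for the height of $k$. Then
$$\sum_i(\operatorname{rank}\pi_iX)\,x^i=\sum_{k\geq1}n_kx^k\prod_{j=1}^{m(k)}\frac{1}{1-x^{2p^j-2}}.$$
This determines the $n_k$ by induction on $k$.
\end{proof}

\begin{cor}\label{same height}
A finite product of Wilson spaces of the same height has a unique infinite loop structure.
\end{cor}

\begin{proof}
The product is $\Omega^\infty T$, where $T$ is a finite sum of spectra $\Sigma^k\BP{n}$ with $k$ of height $n$. If $X$ is connective and $\Omega^\infty X\simeq\Omega^\infty T$, then $X$ is a Wilson spectrum with the same homotopy groups as $T$. In Theorem \ref{structure} we therefore have $T_n\simeq T$ and $T_m=0$ for $m\neq n$. The spectrum $X_{n+1}$ is then arbitrarily highly connected, so it is zero. Hence $X\simeq X_n\simeq T$.
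\end{proof}

Adams and Priddy used their theorem to compare the additive and multiplicative structures on $BSU$. The same comparison can now be made at every height.

\begin{cor}\label{units}
Let $R$ be an $E_\infty$ ring spectrum such that $\tau_{\geq1}R$ is a Wilson spectrum, for example $MU$. Then $\tau_{\geq1}gl_1R$ has a filtration as in Theorem \ref{structure}, with the same layers $T_m$ as $\tau_{\geq1}R$.
\end{cor}

\begin{proof}
The two spectra have equivalent infinite loop spaces, namely the components of $1$ and $0$ in $\Omega^\infty R$. The example follows from Theorem \ref{wilson}, since $MU$ is a sum of suspensions of $BP$.
\end{proof}

\begin{remark}
At $p=2$, the $E_\infty$ ring $tmf_1(3)$ is equivalent as a spectrum to $\BP{2}$ \cite{LN,Lee}. The layers of $\tau_{\geq1}gl_1tmf_1(3)$ are therefore
$$T_0=\Sigma^2H\Z_2,\qquad T_1=\Sigma^4ku\vee\Sigma^6ku,\qquad T_2=\Sigma^{12}\BP{2}.$$
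\end{remark}

\begin{cor}\label{main result}
Let $n\geq0$ and $k\geq1$. The space $\Omega^\infty\Sigma^k\BP{n}$ has a unique infinite loop structure if and only if $k>\kappa_n$.
\end{cor}

\begin{proof}
Let $k>\kappa_n$, and let $X$ be an infinite loop structure on this space. Put $i=k-\kappa_n-1$. Then $\Sigma^{-i}X$ is connective, and looping $i$ times shows that it is an infinite loop structure on $Y_{\kappa_n+1}$. By Corollary \ref{same height}, $\Sigma^{-i}X\simeq\Sigma^{\kappa_n+1}\BP{n}$. So $X\simeq\Sigma^k\BP{n}$.

Now let $1\leq k\leq\kappa_n$, so that $n\geq1$. Apply Theorem \ref{wilson} and Corollary \ref{section} to the fibre sequence
$$\Sigma^{k+|v_n|}\BP{n}\xrightarrow{v_n}\Sigma^k\BP{n}\to\Sigma^k\BP{n-1}.$$
They show that $\Sigma^{k+|v_n|}\BP{n}\vee\Sigma^k\BP{n-1}$ is an infinite loop structure on the same space. It is not equivalent to $\Sigma^k\BP{n}$, whose mod $p$ cohomology is a cyclic, and hence indecomposable, module over the Steenrod algebra.
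\end{proof}

\end{document}
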